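\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\lam}{\lambda}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sM}{\mathsf{M}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Multiplicative Chaos for the Gaussian $\beta$-Ensembles\\ in All Three Phases}
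\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the limit of the normalized powers $|D_N(x)|^\alpha dx$ of the characteristic polynomial of the Gaussian $\beta$-ensemble, for every $\beta>0$ and every $\alpha>-1$. It is a subcritical, critical or atomic Gaussian multiplicative chaos according to whether $|\alpha|$ is below, equal to or above $\sqrt{2\beta}$. We deduce that the centered maximum of $\log|D_N|$ on a bulk interval converges to a randomly shifted Gumbel law, and we prove Fisher--Hartwig asymptotics for all $\beta$. The main tool is a comparison, based on the loop equation, that exchanges the polynomial for a Gaussian field one scale at a time.
\end{abstract}

\section{Introduction}

For $\beta>0$, the Gaussian $\beta$-ensemble is the law on $\R^N$ with density proportional to
\begin{equation}\label{ens}
\prod_{i<j}|\lam_i-\lam_j|^\beta\prod_{i=1}^N e^{-N\beta\lam_i^2}.
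\end{equation}
For $\beta=1,2,4$ it describes the eigenvalues of the Gaussian Orthogonal, Unitary and Symplectic Ensembles. The limiting density of the points is $\rho(x)=\frac2\pi\sqrt{1-x^2}$. We write $D_N(z)=\prod_i(\lam_i-z)$ and
\[
\cL(f)=\sum_i f(\lam_i)-N\int_{-1}^1 f\rho\,dx,\qquad X_N(z)=\sqrt\beta\,\cL(\log|z-\cdot|).
\]

For $\beta=2$, Fyodorov, Khoruzhenko and Simm \cite{FKS} showed that $X_N$ converges, as a generalized function, to the centered Gaussian field $G$ on $(-1,1)$ with covariance $-\log|2(x-y)|$. Let $\mu_\gamma$, $|\gamma|\le\sqrt2$, be the Gaussian multiplicative chaos (GMC) measures of $G$, whose construction is recalled in Section \ref{sketch}. It is natural to compare them with the measures
\[
\mu_{N,\alpha}(dx)=\frac{|D_N(x)|^\alpha}{\E|D_N(x)|^\alpha}\,dx,\qquad x\in(-1,1),
\]
which are defined exactly when $\alpha>-1$. For $\beta=2$, convergence was proved by Berestycki, Webb and Wong \cite{BWW} in the $L^2$-phase, and by Claeys, Fahs, Lambert and Webb \cite{CFLW} for all positive subcritical powers. Kivimae \cite{Ki} proved it for $\beta=1$ with $N$ even and for $\beta=4$, in the range $0<\alpha<\sqrt{\beta/2}$. Bourgade, Mody and Pain \cite{BMP} conjectured that it holds for all $\beta$ and $0<\alpha<\sqrt{2\beta}$. Our main result covers every $\beta$ and every admissible $\alpha$.

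\begin{theorem}\label{GMC}
Let $\beta>0$, $\alpha>-1$ and $\gamma=\alpha/\sqrt\beta$. The following hold in law as $N\to\infty$.
\begin{enumerate}
\item[(i)] If $|\alpha|<\sqrt{2\beta}$, then $\mu_{N,\alpha}\Rightarrow\mu_\gamma$ for the weak topology.
\item[(ii)] If $|\alpha|=\sqrt{2\beta}$, then $\sqrt{\log N}\,\mu_{N,\alpha}\Rightarrow\mu_{\sqrt2}$ for the vague topology on $(-1,1)$.
\item[(iii)] If $\theta=\sqrt{2\beta}/|\alpha|<1$, then for the vague topology on $(-1,1)$,
\[
(\log N)^{3/(2\theta)}(N\rho(x))^{(1/\theta-1)^2}\mu_{N,\alpha}(dx)\Rightarrow\mathcal S(dx).
\]
Here $\mathcal S$ is the atomic measure with $\E e^{-\mathcal S(f)}=\E\exp(-c\,\mu_{\sqrt2}(f^\theta))$ for $f\ge0$, and $c\in(0,\infty)$ depends only on $\alpha$ and $\beta$.
\end{enumerate}
\end{theorem}

Letting $\alpha\to\infty$ in (iii) gives the law of the maximum. Put
\[
\fm(x)=\sqrt\beta\Big(\frac1\beta-\frac12\Big)\log\big(2\sqrt{1-x^2}\big),\qquad \ell_N=\sqrt2\Big(\log N-\frac34\log\log N\Big).
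\]

\begin{corr}\label{max}
For each $\beta>0$ there is $c_\beta\in(0,\infty)$ such that, for every compact interval $I\subset(-1,1)$ of positive length and every $y\in\R$,
\[
\P\Big(\max_I(X_N-\fm)\le \ell_N+y\Big)\to\E\exp\Big(-c_\beta e^{-\sqrt2y}\int_I\rho^2\,d\mu_{\sqrt2}\Big).
\]
\end{corr}

A limit of this type was predicted by Fyodorov and Simm \cite{FS} for $\beta=2$; see \cite{BMP} for general $\beta$. The first order of the maximum is in \cite{BLZ} and the second order is in \cite{AZ}.

More was known on the circle, through the Szeg\H{o} recursion. For the circular $\beta$-ensemble, Lambert and Najnudel \cite{LN} proved subcritical convergence, Paquette and Zeitouni \cite{PZ} proved convergence of the maximum, and the critical chaos in that limit was identified in \cite{LNPZ}. For i.i.d.\ matrices, see \cite{CL,CFG}.

To handle the denominator of $\mu_{N,\alpha}$ we need moment asymptotics. For a smooth function $\cW$ on $\R$ with bounded derivative, expand $\cW=\sum_{k\ge0}\cW_kT_k$ in Chebyshev polynomials on $[-1,1]$, and set
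\[
\mathfrak a(\cW)=\Big(\frac1\beta-\frac12\Big)\Big(\frac{\cW(1)+\cW(-1)}2-\cW_0\Big),\qquad \mathfrak v(\cW)=\frac1{2\beta}\sum_{k\ge1}k\cW_k^2 .
\]

\begin{theorem}\label{FH}
Let $\beta>0$. There is a function $\cC_\beta:(-1,\infty)\to(0,\infty)$ with the following property. For $\cW$ as above, $\alpha_1,\dots,\alpha_n>-1$, $\gamma_j=\alpha_j/\sqrt\beta$, and distinct $x_1,\dots,x_n\in(-1,1)$,
\begin{multline*}
\E\Big[e^{\cL(\cW)+\sum_j\gamma_jX_N(x_j)}\Big]=(1+o(1))\,e^{\mathfrak a(\cW)+\mathfrak v(\cW)/2}\prod_{j<l}|2(x_j-x_l)|^{-\gamma_j\gamma_l}\\
\times\prod_j\cC_\beta(\alpha_j)(N\rho(x_j))^{\gamma_j^2/2}e^{\gamma_j\fm(x_j)-\alpha_j(\cW(x_j)-\cW_0)/\beta}.
\end{multline*}
The error is uniform on compact sets of distinct points.
\end{theorem}

Formulas of this shape were conjectured by Forrester and Frankel \cite{FF}. The case $\beta=2$ is in \cite{Kr,BWW}, and the circular analog is the subject of \cite{CMNN}. For $\beta=1,4$, the product of an orthogonal and a symplectic moment was evaluated in \cite{Ki}. Theorem \ref{FH} gives the two factors separately.

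\begin{remark}
We do not evaluate $c$ or $c_\beta$, and $\cC_\beta$ is given only as a limit of $\mathrm{Sine}_\beta$ expectations, in \eqref{const}. Parts (ii) and (iii) and Corollary \ref{max} do not include the spectral edges, and we treat only the quadratic potential. Part (iii) and Corollary \ref{max} use a theorem of Bertacco and Hairer \cite{BH1} on Gaussian fields, stated as (G3) below. The other results do not use it.
\end{remark}

\subsection{Construction of GMC and sketch of the proof of Theorem \ref{GMC}}\label{sketch}

Let $\Gamma$ be a centered Gaussian field on an interval, with covariance $-\log|u-v|$ plus a smooth function, and let $\Gamma_\epsilon$ be its mollification at scale $\epsilon$. For $|\gamma|<\sqrt2$, the measure $\mu^\Gamma_\gamma$ is the limit of $\exp(\gamma\Gamma_\epsilon-\frac{\gamma^2}2\E\Gamma_\epsilon^2)du$ \cite{Ka}. For $|\gamma|=\sqrt2$ one first multiplies by $\sqrt{\log(1/\epsilon)}$ \cite{DRSV,JSW}. These measures are a.s.\ non-atomic and charge every open interval. We put $\mu_\gamma=\mu^G_\gamma$; it is called $\mu_{\sqrt2\gamma}$ in \cite{Ki}.

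Our proof does not compute second moments of $\mu_{N,\alpha}$. We remove from $X_N$ the scales between $\eta$ and a small fixed $\kappa$, put an independent Gaussian field in their place, and differentiate the Laplace transform of the total mass in $\eta$. By the loop equation, the leading terms cancel.

What remains is a local error of size $(N\eta)^{-1}$, evaluated at a point sampled from the normalized measure. The scales between $\eta$ and $\kappa$ are now independent of the eigenvalues, so this sampling costs only a power of $\log(N\eta)$. We can therefore lower $\eta$ to $L/N$, with $L$ a large constant, in any phase. At that point the small scales of $X_N$ form a stationary mixing functional of the $\mathrm{Sine}_\beta$ process, and Gaussian theory applies.

The comparison combines Gaussian interpolation, as in \cite{Ka,Ch}, with the use of the loop equation as a Stein identity, as in \cite{LLW}. Its quantitative input is the local law of \cite{BMP}.

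\subsection{Outline of the proof of Theorem \ref{FH}}

The same identity gives a first-order differential equation for the moment, in $\eta$ and the positions of the singularities. Along its characteristics the singularities move by $O(N^{-1}\log N)$. At $\eta=L/N$ the moment factorizes, because local statistics at distant points are asymptotically independent. We prove this independence by an argument of Mermin--Wagner type \cite{MW}. Loop equations with singular weights were used for $\beta=2$ in \cite{BF}, and related local limits for all $\beta$ appear in \cite{LP}.

\subsection{Structure of the paper}

Section \ref{prelim} collects known results and states three propositions. Section \ref{secGMC} derives Theorem \ref{GMC} and Corollary \ref{max} from these and Theorem \ref{FH}. The propositions are proved in Sections \ref{secmom}--\ref{seccomp}, and Theorem \ref{FH} in Section \ref{secFH}. These last four sections do not depend on Section \ref{secGMC}.

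\section{Preliminary Results}\label{prelim}

Let $r(z)=\sqrt{z^2-1}$, with $r(z)\sim z$ at infinity, and put
\[
m(z)=\int\frac{\rho(y)\,dy}{z-y}=2(z-r(z)),\qquad S(z)=\sum_i\frac1{z-\lam_i},\qquad \Delta=S-Nm.
\]
Off the real axis, $X_N$ is the real part of a primitive of $\sqrt\beta\Delta$. We use three results on \eqref{ens}.

\begin{itemize}
\item[(R1)] \cite[Theorem 1.1 and Remark 1.3]{BMP} There are $C,y_0>0$ such that $\|\Delta(x+iy)\|_{L^q}\le C\sqrt q/y$ for all $q\ge1$, $|x|\le1$ and $0<y\le y_0$.
\item[(R2)] \cite{Jo} If $\cW$ is smooth with bounded derivative, then $\E e^{\cL(\cW)}\to e^{\mathfrak a(\cW)+\mathfrak v(\cW)/2}$. We write $\cL_\infty$ for the resulting Gaussian limit.
\item[(R3)] \cite{VV} If $x_N\to x\in(-1,1)$, then $\sum_i\delta_{N\rho(x_N)(\lam_i-x_N)}$ converges in law to the $\mathrm{Sine}_\beta$ process of intensity one. This process is stationary. It is tail trivial \cite{AS}, and hence ergodic.
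\end{itemize}

Let $\psi$ be the inverse of $x\mapsto\int_0^x\rho$, and fix a compact interval $J=[u_-,u_+]$ with $\psi(J)\subset(-1,1)$. The map $\psi$ is conformal near $J$. We work in this coordinate, and write $X(\zeta)=X_N(\psi(\zeta))$. Throughout, $\kappa>0$ is small, $L\ge2$, and $N$ is large. Constants $C$ and $O(\cdot)$ may depend on $\beta$, $J$ and the exponents, but not on $N$, $\kappa$, $L$ or the scale $\eta$ below. Dependence on $\kappa$ is shown by a subscript.

For $z$ near $\psi(J)$ with $y=\Im z>0$, let $\delta(z)=1+y\sup_{|w-z|\le y/2}|\Delta(w)|$. By (R1) and Cauchy's formula,
\begin{equation}\label{delta}
\|\delta(z)\|_{L^q}\le C\sqrt q .
\end{equation}

By (R1) and (R2), $X(\cdot+i\kappa)$ has bounded exponential moments of every order, uniformly on $J$, and converges in law in $C(J)$ to a Gaussian process $X_\infty(\cdot+i\kappa)$. With $\omega(z)=z-r(z)$ we have $\log|z-y|=-\log|2\omega|-\sum_{k\ge1}\frac2k\Re(\omega^k)T_k(y)$ on $[-1,1]$. Hence the limiting covariance of $X_N(z)$ and $X_N(w)$ is $-\log|1-\omega(z)\omega(w)|-\log|1-\omega(z)\overline{\omega(w)}|$. The function $\omega$ continues analytically across $(-1,1)$, so
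\begin{equation}\label{macro}
\begin{aligned}
\E X_\infty(u+i\kappa)&=\fm(\psi(u))+O(\kappa),\\
\Cov(X_\infty(u+i\kappa),X_\infty(v+i\kappa))&=-\log|u-v+2i\kappa|-\log\Big|\frac{2(\psi(u)-\psi(v))}{u-v}\Big|+O(\kappa),\\
\Cov(X_\infty(u+i\kappa),\cL_\infty(\cW))&=-\beta^{-1/2}(\cW(\psi(u))-\cW_0)+O(\kappa).
\end{aligned}
\end{equation}
In particular, $\Var X_\infty(u+i\kappa)=\log(\rho(\psi(u))/4\kappa)+O(\kappa)$.

We use the loop equation in the following form.

\begin{lem}\label{loop}
For $z\notin\R$ let $\cD_z=\frac1N\sum_i(z-\lam_i)^{-1}\partial_{\lam_i}$. If $F$ is $C^1$, and $F$ and its gradient grow at most polynomially, then
\[
\E[\cD_zF]=2\beta r(z)\,\E[(\Delta(z)-\cR(z))F],\qquad \cR=\frac{\beta\Delta^2+(\beta-2)S'}{4\beta Nr}.
\]
For $z$ near $\psi(J)$ with $y=\Im z>0$, we have $|\cR(z)|\le C(1+\delta(z)^2/(Ny^2))$.
\end{lem}
\begin{proof}
Integration by parts gives $N\E[\cD_zF]=-\E[F\{(\frac\beta2-1)S'+\frac\beta2(S^2-4NzS+4N^2)\}]$. Since $m^2-4zm+4=0$, we have $S^2-4NzS+4N^2=\Delta^2-4Nr\Delta$. The bound follows from Cauchy's estimate for $\Delta'$.
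\end{proof}

\subsection{The interpolating field}

For $2/N\le\eta\le\kappa$, define
\[
\xi_\eta(u)=X(u)-X(u+i\eta),\qquad A_\eta(u)=\xi_\eta(u)+X(u+i\kappa).
\]
Let $B_\eta$ be a centered stationary Gaussian process, independent of the eigenvalues, with covariance
\begin{equation}\label{Q}
Q_\eta(u)=\int_0^\infty\cos(u\tau)\,\frac{1-(1-e^{-\eta\tau}+e^{-\kappa\tau})^2}{\tau}\,d\tau .
\end{equation}
Thus $A_\kappa+B_\kappa=X$. With $P_y(u)=y/(u^2+y^2)$, we have
\begin{equation}\label{Qprop}
\begin{gathered}
\eta\partial_\eta Q_\eta=-2k_\eta,\qquad k_\eta:=\eta(P_\eta-P_{2\eta}+P_{\eta+\kappa}),\\
|Q_\eta'|\le2/\eta,\qquad Q_\eta(0)=\log(4\kappa/\eta)+O(\eta/\kappa).
\end{gathered}
\end{equation}

\begin{prop}\label{mom}
Let $\gamma_1,\dots,\gamma_n>-1/\sqrt\beta$, and let $u_1,\dots,u_n\in J$ be at mutual distances at least $2/N$. Then for $2/N\le\eta\le\kappa$,
\[
\log\E\exp\Big(\sum_j\gamma_j\xi_\eta(u_j)\Big)\le C\log^2(N\eta).
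\]
\end{prop}

By H\"older's inequality, for $p>1$ close enough to $1$ the variable $F=\exp(\cL(\cW)+\sum_j\gamma_jA_\eta(u_j))$ then satisfies
\begin{equation}\label{Fmom}
\log\E[F^p+F^{1-p}]\le C_\kappa\log^2(N\eta).
\end{equation}

Next, with $\Pi$ a $\mathrm{Sine}_\beta$ process, define the stationary process
\[
W_L(s)=\sqrt\beta\Big(\pi L-\frac12\sum_{t\in\Pi}\log\Big(1+\frac{L^2}{(t-s)^2}\Big)\Big).
\]
It is continuous with values in $[-\infty,\infty)$.

\begin{prop}\label{indep}
Fix $L$, and let $u_1^N,\dots,u_n^N\in J$ satisfy $N|u_j^N-u_l^N|\to\infty$ for $j\ne l$. The processes $s\mapsto\xi_{L/N}(u_j^N+s/N)$, evaluated along finitely many convergent sequences of arguments, converge in law to independent copies of $W_L$. The convergence is joint with that of finitely many statistics $\cL(\cW)$, and these copies are independent of $\cL_\infty$.
\end{prop}

The constant in Theorem \ref{FH} will be
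\begin{equation}\label{const}
\cC_\beta(\alpha)=\lim_{L\to\infty}L^{-\gamma^2/2}\,\E e^{\gamma W_L(0)},\qquad\gamma=\alpha/\sqrt\beta .
\end{equation}

Finally, let $\chi(u)=\exp(-1/((u-u_-)(u_+-u)))$, and let $\cT$ be the cone of functions $f\chi$ with $f$ smooth and strictly positive on $J$. The following comparison is the main step of the paper.

\begin{prop}\label{comp}
Let $\gamma>-1/\sqrt\beta$ and $\varphi\in\cT$, and put $M_\eta=\int_J\varphi e^{\gamma(A_\eta+B_\eta)}du$. Then
\[
\limsup_{N\to\infty}\ \sup_{a>0}\big|\E e^{-aM_\kappa}-\E e^{-aM_{L/N}}\big|\le C\kappa+C_\kappa L^{-1/2},
\]
with constants that do not depend on $\varphi$.
\end{prop}

\subsection{Facts on Gaussian chaos}

\noindent(G1) Suppose that two sequences of smooth Gaussian fields have covariances whose difference is bounded, and tends to zero uniformly away from the diagonal. If the exponentials of one sequence, normalized as in Section \ref{sketch}, converge in law to a non-atomic measure, then those of the other have the same limit \cite[Theorem 1.1]{JS}. Consequently, the law of $\mu_\gamma^\Gamma$ is the same for all approximations used below, and $\psi$ maps $\mu_\gamma^{G\circ\psi}$ to a measure with the law of $\rho\mu_\gamma$.

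\medskip\noindent(G2) Let $\Gamma_t$ be centered continuous Gaussian fields with covariances $K_t$ that are $C^1$ in $t$. Let $\nu$ be a finite measure, and let $dM=e^{\gamma\Gamma_t}d\nu$, with total mass $M$. Gaussian interpolation gives
\begin{equation}\label{interp}
\partial_t\E e^{-M}=\frac{\gamma^2}2\E\Big[e^{-M}\Big(\iint\partial_tK_t\,dM\,dM-\int\partial_tK_t(u,u)\,dM\Big)\Big].
\end{equation}
Since $(M+M^2)e^{-M}$ is bounded, changing the covariance by at most $\epsilon$ changes $\E e^{-M}$ by $O(\epsilon)$, uniformly in $\nu$. The same holds for normalized exponentials and, by mollification, for the measures $\mu_\gamma^\Gamma$.

\medskip\noindent(G3) Fix a smooth, even, nonnegative, positive definite function $\mathfrak k$, supported in $(-1,1)$, with $\mathfrak k(0)=1$. Let $Y_{s,t}$ be the $\star$-scale invariant field with covariance $\int_s^t\mathfrak k(e^y(u-v))dy$. Put $\theta=1$ if $|\gamma|\le\sqrt2$ and $\theta=\sqrt2/|\gamma|$ otherwise, and let
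\[
a_\gamma(t)=\begin{cases}e^{-\gamma^2t/2},&|\gamma|<\sqrt2,\\ \sqrt t\,e^{-t},&|\gamma|=\sqrt2,\\ t^{3/(2\theta)}e^{(1-\sqrt2|\gamma|)t},&|\gamma|>\sqrt2.\end{cases}
\]
Let $W$ be a continuous stationary process, independent of $Y$, with a finite range of dependence and with all exponential moments. Then for fixed $s$ there is $c\in(0,\infty)$ such that, for all continuous $f\ge0$ of compact support,
\begin{equation}\label{G3}
\lim_{t\to\infty}\E\exp\Big(-a_\gamma(t-s)\int fe^{\gamma(Y_{s,t}(u)+W(e^tu))}du\Big)=\E\exp\Big(-c\int f^\theta d\mu_{\theta\gamma}^{Y_{s,\infty}}\Big).
\end{equation}

For $\theta<1$ this is the convergence theorem of Bertacco and Hairer \cite[Theorem C]{BH1}, which extends the case $W=0$ of \cite{MRV}. (One reduces to $s=0$ by scaling, and to range of dependence one by moving the last increments of $Y$ into $W$.)

For $\theta=1$ it holds with $c=\E e^{\gamma W(0)}$, for an elementary reason. The measures $\nu_t=a_\gamma(t-s)fe^{\gamma Y_{s,t}}du$ converge to a non-atomic limit \cite{Ka,DRSV}. Given $Y$, the variance of $\int e^{\gamma W(e^tu)}d\nu_t$ is at most $C\nu_t^{\otimes2}\{|u-v|\le Ce^{-t}\}$, which tends to zero in probability.

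\section{Proof of Theorem \ref{GMC}}\label{secGMC}

We begin with a lemma that compares two random densities through their finite-dimensional laws.

\begin{lem}\label{sample}
Let $H_N,H_N'$ be random functions on $J$, and let $1<p\le2$. Assume that $\E[e^{pH}+e^{(1-p)H}]$ is bounded, uniformly in $N$ and on $J$, for $H=H_N$ and $H=H_N'$. Assume also that for each $k$ the Prokhorov distance between the laws of $(H_N(u_j))_{j\le k}$ and $(H'_N(u_j))_{j\le k}$ tends to zero, uniformly in $u_1,\dots,u_k$. Then
\[
\sup_\nu\big|\E e^{-\nu(e^{H_N})}-\E e^{-\nu(e^{H_N'})}\big|\to0,
\]
where $\nu$ ranges over the finite measures on $J$.
\end{lem}
\begin{proof}
Write $\nu=a\sigma$ with $\sigma$ a probability measure, and sample $U_1,\dots,U_k$ independently from $\sigma$. By the von Bahr--Esseen inequality, the average $\frac1k\sum_je^{H(U_j)}$ differs from $\sigma(e^H)$ by $O(k^{1/p-1})$ in $L^p$. By Jensen's inequality, $\E\sigma(e^H)^{1-p}\le C$. So the difference of the logarithms of these two quantities tends to zero in probability as $k\to\infty$, uniformly in $N$ and $\sigma$. To conclude, note that $t\mapsto\exp(-ae^t)$ and $(t_j)\mapsto\exp(-\frac ak\sum_je^{t_j})$ are bounded and Lipschitz, uniformly in $a$.
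\end{proof}

\begin{prop}\label{unnorm}
Let $\alpha>-1$ and $\gamma=\alpha/\sqrt\beta$. There is $c(\gamma)\in(0,\infty)$ such that, for every continuous $f\ge0$ with compact support in $(-1,1)$,
\[
\E\exp\Big(-a_\gamma(\log N)\int fe^{\gamma(X_N-\fm)}dx\Big)\to\E\exp\Big(-c(\gamma)\int f^\theta\rho^{1-\theta+\theta^2\gamma^2/2}d\mu_{\theta\gamma}\Big).
\]
If $\theta=1$, then $c(\gamma)=\cC_\beta(\alpha)$.
\end{prop}
\begin{proof}
In this proof $\rho$ and $\fm$ are regarded as functions of $u$ through $\psi$. For $\varphi\in\cT$ let
\begin{align*}
\Lambda_N(\varphi)&=\E\exp\Big(-a_\gamma(\log N)\int_J\varphi e^{\gamma X}du\Big),\\
\Lambda(c,\varphi)&=\E\exp\Big(-c\int_J\varphi^\theta e^{\theta\gamma\fm}\rho^{\theta^2\gamma^2/2}d\mu_{\theta\gamma}^{G\circ\psi}\Big).
\end{align*}
Fix $\kappa$. We make a sequence of replacements in $\Lambda_N(\varphi)$. Each costs $O(\kappa)+o(1)$, where the $O(\kappa)$ term is uniform in $\varphi$.

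\emph{Step 1.} Choose $L\ge1/\kappa$ with $C_\kappa L^{-1/2}\le\kappa$, and put $\eta=L/N$. By Proposition \ref{comp}, we may replace $X$ by $A_\eta+B_\eta$.

\emph{Step 2.} We decompose $B_\eta$ in Fourier space, much as in \cite[Proposition B]{BH2}. Write $\mathfrak k(u)=\int_0^\infty\cos(u\tau)\,d\vartheta(\tau)$, where $\vartheta$ is a smooth distribution function with $\vartheta(0)=0$ and rapidly decaying tail. For $b>0$ put $s=\log(1/\kappa)+b$ and $t=\log(1/\eta)-b$. The spectral density of $Y_{s,t}$ is $(\vartheta(e^{-s}\tau)-\vartheta(e^{-t}\tau))/\tau$. Subtracting it from the density in \eqref{Q} leaves
\[
\tau^{-1}\big[g_1(\kappa\tau)+g_2(\eta\tau)-2e^{-\kappa\tau}(1-e^{-\eta\tau})\big],
\]
where $g_1(\tau)=1-e^{-2\tau}-\vartheta(e^{-b}\tau)$ and $g_2(\tau)=\vartheta(e^b\tau)-(1-e^{-\tau})^2$.

The last term has integral $O(\eta/\kappa)$. The negative parts satisfy
\[
g_1^-\le\min\big(e^{-2\tau},\vartheta(e^{-b}\tau)\big),\qquad g_2^-\le\min\big((1-e^{-\tau})^2,1-\vartheta(e^b\tau)\big).
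\]
By dominated convergence we can choose $b$ with $\int(g_1^-+g_2^-)\,d\tau/\tau\le\kappa$. The positive parts are $O(\tau)$ at zero and decay rapidly. They are therefore the spectral data of independent smooth stationary Gaussian processes $Z(u)$ and $Z'(Nu)$, where the laws of $Z$ and $Z'$ do not depend on $N$. By (G2), applied given the eigenvalues, we may replace $B_\eta(u)$ by $Y_{s,t}(u)+Z(u)+Z'(Nu)$.

\emph{Step 3.} Let $W=W_L+Z'$. This process is mixing of all orders: on bounded windows whose mutual distances diverge, its finite-dimensional laws converge to those of independent copies. For $Z'$ this is the Riemann--Lebesgue lemma. For $W_L$ it follows from Proposition \ref{indep}, by letting $N$ grow fast enough relative to the distances.

We approximate $W$ by a process with a finite range of dependence. Take a Poisson process $\{t_j\}$ of intensity $1/R$, and independent copies $W_j$ of $W$ truncated to take values in $[-R,R]$. Set
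\[
\phi_j(y)=\big(e^{R^2-|y-t_j|}-1\big)_+,\qquad W^R=\frac{\sum_j\phi_jW_j}{1+\sum_j\phi_j}.
\]
Then $W^R$ is bounded, continuous and stationary, with range of dependence $2R^2$. By convexity, $\E e^{qW^R(0)}\le1+\E e^{qW(0)}$. This is finite for $q>-1/\sqrt\beta$, by Propositions \ref{mom} and \ref{indep} and Fatou's lemma. On a given bounded window, the normalized weight of the nearest $t_j$ tends to one in probability as $R\to\infty$.

For an arbitrary sequence $R_N\to\infty$, consider
\[
H_N(u)=\gamma\big(A_\eta(u)+Z'(Nu)\big),\qquad H_N'(u)=\gamma\big(X_\infty(u+i\kappa)+W^{R_N}(Nu)\big),
\]
where the two terms of $H_N'$ are independent. Given points $u_1^N,\dots,u_k^N$, pass to a subsequence along which they converge and each $N(u_j^N-u_l^N)$ either converges or diverges. This groups the points into clusters. By Proposition \ref{indep} and the mixing property, both vectors have the same limit: $X_\infty$ plus an independent copy of $W$ on each cluster, times $\gamma$.

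Thus Lemma \ref{sample} applies, conditionally on $Y$ and $Z$. Since $R_N$ was arbitrary, for every large enough fixed $R$ we may replace $A_\eta(u)+Z'(Nu)$ by $X_\infty(u+i\kappa)+W^R(Nu)$. We also take $R$ so large that $\E e^{\gamma W^R(0)}=e^{O(\kappa)}\E e^{\gamma W(0)}$.

\emph{Step 4.} Both $Ne^{-t}$ and $a_\gamma(\log N)/a_\gamma(t-s)$ have positive finite limits. Applying (G3), given $Z$ and $X_\infty$, we see that the expression obtained so far converges to
\[
\E\exp\Big(-c'\int_J\varphi^\theta e^{\theta\gamma(Z+X_\infty(\cdot+i\kappa))}d\mu_{\theta\gamma}^{Y_{s,\infty}}\Big),
\]
where $c'\in(0,\infty)$ does not depend on $\varphi$.

Let $\Gamma$ be the centered version of $Y_{s,\infty}+Z+X_\infty(\cdot+i\kappa)$. By (G1) and \eqref{macro}, the last integral has the law of a deterministic constant times $\int\varphi^\theta e^{\theta\gamma\fm+O(\kappa)}\rho^{\theta^2\gamma^2/2}d\mu_{\theta\gamma}^\Gamma$. The spectral density of $Y_{s,\infty}+Z$ is $(1-e^{-2\kappa\tau}+g_1^-(\kappa\tau))/\tau$, so its covariance is $\log(|u-v+2i\kappa|/|u-v|)+O(\kappa)$. By \eqref{macro}, the covariances of $\Gamma$ and $G\circ\psi$ differ by $O(\kappa)$. So (G2) gives a constant $c^{(\kappa)}\in(0,\infty)$ with
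\begin{equation}\label{approx}
\limsup_{N\to\infty}|\Lambda_N(\varphi)-\Lambda(c^{(\kappa)},\varphi)|\le C\kappa\qquad\text{for all }\varphi\in\cT.
\end{equation}

\emph{Step 5.} We have $\Lambda(c,a\varphi)=\Lambda(ca^\theta,\varphi)$, and $c\mapsto\Lambda(c,\varphi)$ decreases strictly and continuously from $1$ to $0$. Choose $a$ with $\Lambda(c^{(\kappa)},a\varphi)=1/2$, and apply \eqref{approx} to $a\varphi$ with two values $\kappa$ and $\kappa'$. This shows that $c^{(\kappa')}/c^{(\kappa)}\to1$ as $\kappa,\kappa'\to0$. Hence $c^{(\kappa)}$ has a limit $c(\gamma)\in(0,\infty)$, and $\Lambda_N(\varphi)\to\Lambda(c(\gamma),\varphi)$.

When $\theta=1$, the constants above combine to give
\[
\log c^{(\kappa)}=\log\E e^{\gamma W_L(0)}+\frac{\gamma^2}2\big(t-s+\Var Z+\Var Z'-\log(4\kappa N)\big)+O(\kappa).
\]
By Step 2 and \eqref{Qprop}, $t-s+\Var Z+\Var Z'=\log(4\kappa N/L)+O(\kappa)+o(1)$. Then \eqref{const} gives $c(\gamma)=\cC_\beta(\alpha)$.

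Taking $\varphi=a\chi$ with $a\to0$ shows that $a_\gamma(\log N)\int\chi e^{\gamma X}du$ is tight. Any continuous $\varphi\ge0$ supported in the interior of $J$ is within $\epsilon\chi$ of an element of $\cT$, so the convergence extends to such $\varphi$. Comparing nested intervals shows that $c(\gamma)$ does not depend on $J$. Finally, take $\varphi=fe^{-\gamma\fm}/\rho$ and change variables using (G1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{GMC}]
By Theorem \ref{FH} with $n=1$, locally uniformly on $(-1,1)$,
\[
\mu_{N,\alpha}(dx)=(1+o(1))\,\cC_\beta(\alpha)^{-1}(N\rho)^{-\gamma^2/2}e^{\gamma(X_N-\fm)}dx .
\]
Insert this in Proposition \ref{unnorm}, and recall that $\mu_{-\sqrt2}$ has the law of $\mu_{\sqrt2}$. If $\theta=1$, the powers of $\rho$ and the constants cancel. If $\theta<1$, then $\gamma^2/2=\theta^{-2}$. The normalization in (iii) then contributes $\rho^{1-2/\theta}$ to the test function, and its $\theta$-th power cancels $\rho^{2-\theta}$. This proves vague convergence in all three cases. In case (i), $\E\mu_{N,\alpha}(dx)=dx$, so the mass near $\pm1$ is uniformly small in probability and the convergence is weak.
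\end{proof}

\begin{proof}[Proof of Corollary \ref{max}]
Let $H=X_N-\fm-\ell_N$, and for $\gamma\ge2$ let $F_\gamma(I)=\gamma^{-1}\log(N\int_Ie^{\gamma H}dx)$. Since $a_\gamma(\log N)=Ne^{-\gamma\ell_N}$ and $\mu_{\sqrt2}$ has no atoms, Proposition \ref{unnorm} gives
\begin{equation}\label{soft}
\sqrt2F_\gamma(I)\Rightarrow\log c(\gamma)+\log\int_I\rho^{2-\theta}d\mu_{\sqrt2}+\theta\log S_\theta .
\end{equation}
Here $S_\theta$ is independent of $\mu_{\sqrt2}$, with $\E e^{-aS_\theta}=e^{-a^\theta}$. As $\theta\to0$, $S_\theta^{-\theta}$ converges in law to a standard exponential variable.

We compare $F_\gamma$ with the maximum. First, $e^{\gamma H}\le e^{(\gamma-2)\max_IH}e^{2H}$ on $I$, so
\begin{equation}\label{low}
\gamma F_\gamma(I)\le(\gamma-2)\max_IH+2F_2(I).
\end{equation}

For the other direction, let $I'\subset(-1,1)$ be a compact interval containing $I$ in its interior, and put $y=1/(\gamma N)$. The zeros of $D_N$ are real and $m$ is bounded. So for $x\in I$,
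\[
X_N(x)\le X_N(x+iy)+\frac C\gamma=\frac1\pi\int P_y(x-x')X_N(x')\,dx'+\frac C\gamma .
\]
The integral outside $I'$ is at most $Cy\int|X_N(x')|(1+x'^2)^{-1}dx'$, and this last integral has expectation $O(N)$. On $I'$ the Poisson kernel has mass $1-O(y)$ and is bounded by $\gamma N/\pi$. Jensen's inequality gives
\begin{equation}\label{up}
\max_IH\le F_\gamma(I')+\gamma^{-1}(\log\gamma+\Theta_N)+o_{\P}(1),
\end{equation}
where $(\Theta_N)$ is a tight sequence that does not depend on $\gamma$.

Taking $\gamma=3$ in \eqref{low} and \eqref{up} shows that $\max_IH$ is tight. It follows that $F_\gamma(I)\le\max_IH\le F_\gamma(I')$, up to errors that vanish in probability as $N\to\infty$ and then $\gamma\to\infty$. By \eqref{soft}, $\log c(\gamma)$ stays bounded as $\gamma\to\infty$. Let $c_\beta$ be a subsequential limit of $c(\gamma)$. Pass to the limit along this subsequence, and then let $I'$ decrease to $I$.
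\end{proof}

\section{Proof of Proposition \ref{mom}}\label{secmom}

Let $x_j=\psi(u_j)$. These points are at mutual distances at least $2/N$, since $\rho<1$. Integrating (R1) along a path from $x_j+i/N$ to $\psi(u_j+i\eta)$ gives
\[
\|X_N(x_j+i/N)-X(u_j+i\eta)\|_{L^q}\le C\sqrt q\log(N\eta).
\]
So the logarithm of each fixed exponential moment of this difference is $O(\log^2(N\eta))$. Moreover $X_N(x_j)-X_N(x_j+i/N)=-\sqrt\beta V_{j,0}+O(1)$, where
\[
V_{j,\epsilon}=\frac12\sum_i\log\frac{N^2(\lam_i-x_j)^2+1}{N^2(\lam_i-x_j)^2+\epsilon^2}\ge0\qquad(0\le\epsilon\le1).
\]
By H\"older's inequality and monotone convergence, it suffices to show the following. For $0<a<1$ and $V=\sum_jV_{j,\epsilon}$, the quantity $\E e^{aV}$ is bounded uniformly in $N$ and $\epsilon\in(0,1]$.

Let $\Q$ be the probability measure proportional to $e^{aV}\P$. Its relative entropy is $a\E_\Q V-\log\E e^{aV}$. This is nonnegative, so it is enough to bound $\E_\Q V$. It is also at most $a\E_\Q V$.

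Fix $j$, and put $t_i=N(\lam_i-x_j)$ and $\sigma=S(x_j+i/N)/N$. By (R1), $\E e^{c|\sigma|^2}\le C$ for some $c>0$. The entropy inequality then gives
\begin{equation}\label{ent}
\E_\Q|\sigma|^2\le C(1+\E_\Q V).
\end{equation}
We also have $\sum_i(1+t_i^2)^{-1}=|\Im\sigma|$, so at most $5|\sigma|$ of the $t_i$ lie in $[-2,2]$.

Choose $b\in(a,1)$ and let $d(t)=\operatorname{sgn}(t)(|t|^b-|t|)1_{|t|\le1}$. This function is absolutely continuous, with $d'\ge-1$. Integration by parts under $\Q$ gives
\[
0=\E_\Q\Big[\sum_id'(t_i)+\sum_id(t_i)\big(a\,\partial_{t_i}V-2\beta\lam_i\big)+\beta\sum_{i<l}\frac{d(t_i)-d(t_l)}{t_i-t_l}\Big].
\]
For $|t_i|<1$ we have $d'(t_i)=b|t_i|^{b-1}-1$ and $d(t_i)\partial_{t_i}V\ge-|t_i|^{b-1}-C$. Each pair in $[-2,2]$ contributes at least $-\beta$. For the remaining pairs, comparison with $\sigma$ shows that $|\sum_{|t_l|>2}(t_i-t_l)^{-1}|\le C|\sigma|$ when $|t_i|\le1$. Hence
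\[
(b-a)\,\E_\Q\sum_{|t_i|\le1}|t_i|^{b-1}\le C(1+\E_\Q|\sigma|^2).
\]
For every $\epsilon'>0$ we have $V_{j,\epsilon}\le\epsilon'\sum_{|t_i|\le1}|t_i|^{b-1}+C_{\epsilon'}|\sigma|$. Summing over $j$ and using \eqref{ent}, we obtain
\[
\E_\Q V\le C\epsilon'(1+\E_\Q V)+C_{\epsilon'}(1+\E_\Q V)^{1/2}.
\]
As $\E_\Q V$ is finite, a small choice of $\epsilon'$ bounds it uniformly. \qed

\section{Proof of Proposition \ref{indep}}\label{secindep}

Let $x_j=\psi(u_j^N)$ and $\Pi_j^N=\sum_i\delta_{N\rho(x_j)(\lam_i-x_j)}$. Pass to a subsequence along which the $x_j$ converge, and the $\Pi_j^N$ and the given linear statistics converge jointly. By (R3), each limit $\Pi_j$ is a $\mathrm{Sine}_\beta$ process. We first show that $\Pi_1$ is independent of all the other limits. The same argument applies to each $\Pi_j$, which gives joint independence.

Choose $y=y_N\to0$ with $Ny\to\infty$ and $y/|x_1-x_j|\to0$ for $j\ge2$. Fix $T\ge1$, and let
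\[
h(\lam)=\frac1{NT}\int_y^{e^Ty}P_s(\lam-x_1)\,ds,\qquad\nabla=\sum_ih(\lam_i)\partial_{\lam_i}.
\]
Lemma \ref{loop} gives $\E[\nabla F]=\E[\Xi F]$, where
\[
\Xi=-\frac{2\beta}T\int_y^{e^Ty}\Im\big(r\,(\Delta-\cR)\big)(x_1+is)\,ds .
\]
The contribution of $\cR$ is $O_T(y+1/(Ny))$ in $L^2$.

For the contribution of $\Delta$, apply Lemma \ref{loop} at $z=x_1+is$ with $F=\Delta(w)$ and $w=x_1\pm is'$, where $s,s'\in[y,e^Ty]$. We have
\[
\cD_z\Delta(w)=\partial_w\frac{S(z)-S(w)}{N(z-w)}.
\]
By \eqref{delta}, replacing $S$ by $Nm$ here costs $O_T(1/(Ny^3))$ in $L^1$, and the resulting expression is $O((s+s')^{-2})$. Also $\E|\cR(z)\Delta(w)|=o(y^{-2})$. Hence $|\E\Delta(z)\Delta(w)|\le C(s+s')^{-2}+o(y^{-2})$. Integrating in $s$ and $s'$ gives $\limsup_N\E\Xi^2\le C/T$.

Now take $F=e^{i\Pi_1^N(f)}F_1$, where $F_1=\exp(i\sum_{j\ge2}\Pi_j^N(f_j)+i\cL(\cW))$ and $f,f_j\in C_c^\infty$. The function $Nh$ tends to $1$ within distance $O(1/N)$ of $x_1$, and to $0$ within distance $O(1/N)$ of each other $x_j$. By (R1), $\E\sum_ih(\lam_i)=O_T(y)$, and the numbers of points in these windows have bounded second moments. Therefore, in the limit,
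\[
\big|\E[\Pi_1(f')e^{i\Pi_1(f)}F_1]\big|\le CT^{-1/2}.
\]
Since $T$ is arbitrary, the left side is zero. Applying this to translates of $f$ shows that $\E[e^{i\Pi_1(f(\cdot+s))}F_1]$ does not depend on $s$. Averaging over $s$ and using the ergodicity of $\Pi_1$, we find that it equals $\E[e^{i\Pi_1(f)}]\,\E[F_1]$. This is the claimed independence.

It remains to identify $\xi_{L/N}$. Let $s_N\to s$ and $x=\psi(u_j^N+s_N/N)$. Then $N\rho(x_j)(x-x_j)\to s$, and
\[
\psi\big(u_j^N+(s_N+iL)/N\big)=x+\frac{iL}{N\rho(x_j)}+O_L(N^{-2}).
\]
By \eqref{delta}, the last term changes $X_N$ by $o_\P(1)$. Since $-\Im m(x+i0)=\pi\rho(x)$, we obtain
\[
\xi_{L/N}(u_j^N+s_N/N)=\sqrt\beta\Big(\pi L-\frac12\sum_{t\in\Pi_j^N}\log\Big(1+\frac{L^2}{(t-s-o(1))^2}\Big)\Big)+o_\P(1).
\]
By (R1), the terms with $|t|>R$ have total expectation $O_L(1/R)$ for large $R$ and $N$. Almost surely $\Pi_j$ has no point at $s$. The continuous mapping theorem completes the proof. \qed

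\section{Proof of Proposition \ref{comp}}\label{seccomp}

We need two lemmas. The first bounds the cost of sampling a point from a tilted measure.

\begin{lem}\label{gibbs}
Let $\sigma$ be a probability measure, and let $w>0$ and $g\ge0$ be random functions. Suppose that $\E\sigma(w^p+w^{1-p})\le e^K$ with $p>1$ and $K\ge1$, and let $p'=p/(p-1)$. Then
\[
\E\frac{\sigma(gw)}{\sigma(w)}\le e^2\big(\E\sigma(g^{q})\big)^{1/q},\qquad q=Kp'^2 .
\]
\end{lem}
\begin{proof}
Put $l=Kp'$. Two applications of Jensen's inequality give
\[
\frac{\sigma(gw)}{\sigma(w)}\le\sigma(g^lw)^{1/l}\sigma(w)^{-1/l}\le\sigma(g^lw)^{1/l}\sigma(w^{1-p})^{1/(l(p-1))}.
\]
The two exponents on the right sum to $1/K\le1$. By H\"older's inequality, the expectation is at most $(\E\sigma(g^lw))^{1/l}e^{1/p}$. Finally, $\E\sigma(g^lw)\le(\E\sigma(g^{lp'}))^{1/p'}e^{K/p}$.
\end{proof}

The second lemma is the basic computation. For $u\in J$ put $\zeta=u+i\eta$ and $z=\psi(\zeta)$, and define
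\[
h_u(\lam)=\frac1N\Re\frac{i\eta\psi'(\zeta)}{2\sqrt\beta\,r(z)(z-\lam)},\qquad\nabla_u=\sum_ih_u(\lam_i)\partial_{\lam_i},\qquad \tilde h_u(v)=\frac{h_u(\psi(v))}{\psi'(v)}.
\]
Then $|\tilde h|\le C/N$ and $|\partial_u\tilde h|+|\partial_v\tilde h|\le C/(N\eta)$. The errors will be controlled by
\[
\cE(u)=\eta+\frac{\delta(\psi(u+i\eta))^2+\delta(\psi(u+i\kappa))}{N\eta}.
\]
By \eqref{delta}, $\|\cE(u)-\eta\|_{L^q}\le Cq/(N\eta)$.

\begin{lem}\label{key}
For $F$ as in Lemma \ref{loop},
\begin{equation}\label{stein}
\E[F\,\eta\partial_\eta X(u+i\eta)]=\E[\nabla_uF]+\E[\cR_uF],\qquad\text{where }|\cR_u|\le C\cE(u).
\end{equation}
Moreover, for $u,v\in J$ with $\psi(v)\notin\{\lam_i\}$,
\begin{equation}\label{kernel}
(\nabla_u+\tilde h_u(v)\partial_v)A_\eta(v)=-k_\eta(u-v)+O(\cE(u)+\cE(v)).
\end{equation}
\end{lem}
\begin{proof}
Since $\eta\partial_\eta X(u+i\eta)=\sqrt\beta\Re(i\eta\psi'(\zeta)\Delta(z))$, Lemma \ref{loop} gives \eqref{stein} with $\cR_u=\sqrt\beta\Re(i\eta\psi'(\zeta)\cR(z))$.

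For \eqref{kernel}, first let $w=\psi(v+iy)$ with $y\in\{\eta,\kappa\}$. Then
\[
\cD_zX_N(w)=\frac{\sqrt\beta}{2N}\Big(\frac{S(z)-S(w)}{z-w}+\frac{S(z)-S(\bar w)}{z-\bar w}\Big).
\]
The two divided differences of $\Delta$ are $O((\delta(z)+\delta(w))/\eta^2)$. Also $m(z)-m(w)=O(|z-w|)$ and $m(z)-m(\bar w)=-4r(z)+O(|z-\bar w|)$, because $r$ changes sign across the cut. Therefore
\begin{equation}\label{DX}
\frac{\cD_zX_N(w)}{2\sqrt\beta\,r(z)}=-\frac1{z-\bar w}+O\Big(1+\frac{\delta(z)+\delta(w)}{N\eta^2}\Big).
\end{equation}
In addition, $\tilde h_u(v)\partial_vX(v+iy)=O(\delta(w)/(N\eta))$.

At the real point $x=\psi(v)$, the singular terms cancel:
\[
\Big(\cD_z+\frac{\partial_x}{N(z-x)}\Big)X_N(x)=\sqrt\beta\,\frac{S(z)/N-2x}{z-x}=\sqrt\beta\Big(2-\frac{2r(z)}{z-x}+\frac{\Delta(z)}{N(z-x)}\Big).
\]
After division by $2\sqrt\beta r(z)$, this has the form \eqref{DX} with $w=x$ and without $\delta(w)$.

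Now multiply by $i\eta\psi'(\zeta)$ and take real parts. Since $\psi$ is conformal, for $y\in\{0,\eta,\kappa\}$ we have
\[
\Re\frac{i\eta\psi'(\zeta)}{\psi(\zeta)-\psi(v-iy)}=\eta P_{\eta+y}(u-v)+O(\eta).
\]
Adding the three terms of $A_\eta$ with their signs gives \eqref{kernel}.
\end{proof}

\begin{remark}\label{reg}
We apply \eqref{stein} to functionals that are singular when $\psi(v)$ meets an eigenvalue. To justify this, replace $|D_N(x)|$ by $|D_N(x+i\epsilon)|$ in the term $X(v)$ of $A_\eta(v)$. The contribution of $\log|D_N|$ to \eqref{kernel} becomes $\sqrt\beta$ times
\[
\sum_i\frac{h_u(x)-h_u(\lam_i)}{x-\lam_i}\cdot\frac{(x-\lam_i)^2}{(x-\lam_i)^2+\epsilon^2}.
\]
For fixed $N$ this is bounded, and it converges to its unregularized value for $x\notin\{\lam_i\}$. All exponents of $|D_N|$ exceed $-1$. Dominated convergence therefore lets us send $\epsilon\to0$ in the differential inequalities below, after integration in $\eta$. We omit $\epsilon$ from the notation.
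\end{remark}

\begin{proof}[Proof of Proposition \ref{comp}]
Let $\sM=a\varphi e^{\gamma(A_\eta+B_\eta)}$ and $M=\int_J\sM$, and write $\langle g\rangle=M^{-1}\int_Jg\sM$. By \eqref{interp} and \eqref{Qprop},
\begin{multline}\label{deriv}
\eta\partial_\eta\E e^{-M}=\gamma\int_J\E\big[\sM(u)e^{-M}\eta\partial_\eta X(u+i\eta)\big]du\\
+\gamma^2\E\Big[e^{-M}\Big(k_\eta(0)M-\iint k_\eta(u-v)\sM(u)\sM(v)\,du\,dv\Big)\Big].
\end{multline}
By \eqref{stein}, applied given $B_\eta$, the first term on the right equals
\begin{equation}\label{first}
\gamma\,\E\Big[e^{-M}\Big(\int\cR_u\sM(u)\,du+\int(\nabla_u\sM)(u)\,du-\iint\sM(u)(\nabla_u\sM)(v)\,dv\,du\Big)\Big].
\end{equation}
By \eqref{kernel},
\begin{align*}
(\nabla_u\sM)(v)={}&\sM(v)\big[-\gamma k_\eta(u-v)+O(\cE(u)+\cE(v))\big]-\tilde h_u(v)\sM'(v)\\
&+\tilde h_u(v)\sM(v)\Big[\frac{\varphi'(v)}{\varphi(v)}+\gamma B_\eta'(v)\Big].
\end{align*}
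We insert this in \eqref{first}. The terms containing $k_\eta$ cancel the second line of \eqref{deriv} exactly.

The terms containing $\sM'$ are integrated by parts, in $v$ for the double integral and in $u$ for the single integral. There are no boundary terms, and the bounds on the derivatives of $\tilde h$ show that the result is $O(1/(N\eta))$.

For the terms containing $B'_\eta$ we use Gaussian integration by parts. Since $|Q_\eta'|\le2/\eta$, they are bounded by $C(N\eta)^{-1}\E[(M+M^3)e^{-M}]$, which is again $O(1/(N\eta))$. We arrive at
\[
|\eta\partial_\eta\E e^{-M}|\le C\,\E\langle\cE\rangle+CN^{-1}\E\langle|\varphi'/\varphi|\rangle,
\]
where $C$ does not depend on $a$ or $\varphi$.

To bound the first term, condition on $B_\eta$ and apply Lemma \ref{gibbs} with $\sigma$ proportional to $\varphi e^{\gamma B_\eta}du$, with $w=e^{\gamma A_\eta}$, and with $g=\cE-\eta$. Both $w$ and $g$ are independent of $B_\eta$. By \eqref{Fmom} we may take $K=C_\kappa\log^2(N\eta)$, so
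\[
\E\langle\cE\rangle\le\eta+C_\kappa\frac{\log^2(N\eta)}{N\eta}.
\]

For the second term, apply the lemma with $\sigma$ proportional to $\varphi\,du$, with $w=e^{\gamma(A_\eta+B_\eta)}$, and with $K=C_\kappa\log^2N$. The form of $\chi$ gives $\|\varphi'/\varphi\|_{L^q(\sigma)}\le C_\varphi q^2$. So this term is $O_{\kappa,\varphi}(N^{-1}\log^4N)$.

Integrating against $d\eta/\eta$ over $[L/N,\kappa]$ gives $C\kappa+C_\kappa L^{-1}\log^2L+o(1)$, uniformly in $a$.
\end{proof}

\section{Proof of Theorem \ref{FH}}\label{secFH}

For uniformity, we let the $x_j$ depend on $N$ and converge to distinct points. Choose $J$ with the limits of $u_j=\psi^{-1}(x_j)$ in its interior. Constants may now also depend on $\cW$ and on the separation of the points. Put
\[
F=\exp\Big(\cL(\cW)+\sum_j\gamma_jA_\eta(v_j)\Big),\qquad\mathcal Z(\eta,v)=\E F .
\]
The moment we want is $\mathcal Z(\kappa,u)$. Let $v(\eta)$ solve
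\[
\eta\,\frac{dv_l}{d\eta}=-\sum_j\gamma_j\tilde h_{v_j}(v_l),\qquad v_l(\kappa)=u_l .
\]
Then $|v_l(\eta)-u_l|\le CN^{-1}\log N$ for $L/N\le\eta\le\kappa$.

By \eqref{stein}, $\eta\partial_\eta\mathcal Z=-\sum_j\gamma_j\E[\nabla_{v_j}F+\cR_{v_j}F]$. The motion of $v$ supplies exactly the terms $\tilde h_{v_j}(v_l)\partial_{v_l}$ needed in \eqref{kernel}. With Remark \ref{reg} understood, we obtain
\[
\eta\frac d{d\eta}\log\mathcal Z(\eta,v(\eta))=\sum_{j,l}\gamma_j\gamma_lk_\eta(v_j-v_l)+O\Big(\sum_j\frac{\E[(\cE(v_j)+|\nabla_{v_j}\cL(\cW)|)F]}{\E F}\Big).
\]
For $j\ne l$ we have $k_\eta(v_j-v_l)=O(\eta)$. With $z=\psi(v_j+i\eta)$, the Cauchy--Schwarz inequality gives
\[
|\nabla_{v_j}\cL(\cW)|\le\frac{C\eta}N\sum_i\frac1{|z-\lam_i|}\le C\Big(\frac{\eta|\Im S(z)|}N\Big)^{1/2}\le C\big(\sqrt\eta+\cE(v_j)\big).
\]
Apply Lemma \ref{gibbs} with $\sigma=\P$ and $w=F$, using \eqref{Fmom}. The error term is then $O(\sqrt\eta)+O_\kappa(\log^2(N\eta)/(N\eta))$. Integrating and using \eqref{Qprop},
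\begin{equation}\label{flow}
\log\mathcal Z(\kappa,u)=\log\mathcal Z(L/N,v(L/N))+\sum_j\frac{\gamma_j^2}2\log\frac{4\kappa N}L+O(\sqrt\kappa)+O_\kappa(L^{-1/2})+o(1).
\end{equation}

At $\eta=L/N$ the variables $F$ are uniformly integrable, by \eqref{Fmom}. Proposition \ref{indep} therefore gives
\[
\mathcal Z(L/N,v(L/N))=(1+o(1))\prod_j\E e^{\gamma_jW_L(0)}\cdot\E\exp\Big(\cL_\infty(\cW)+\sum_j\gamma_jX_\infty(u_j+i\kappa)\Big).
\]
We evaluate the Gaussian expectation with \eqref{macro}. The variances $\log(\rho(x_j)/4\kappa)$ cancel the factors $4\kappa$ in \eqref{flow}.

Let $\mathcal M_N$ be the right side of the formula in Theorem \ref{FH}, without the factors $1+o(1)$ and $\cC_\beta(\alpha_j)$. Let $c_L(\gamma)=L^{-\gamma^2/2}\E e^{\gamma W_L(0)}$. We have shown that
\begin{equation}\label{last}
\limsup_{N\to\infty}\Big|\log\frac{\mathcal Z(\kappa,u)}{\mathcal M_N}-\sum_j\log c_L(\gamma_j)\Big|\le C\sqrt\kappa+C_\kappa L^{-1/2}.
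\end{equation}
The ratio $\mathcal Z(\kappa,u)/\mathcal M_N$ depends on neither $\kappa$ nor $L$. Taking $n=1$ and comparing two values of $L$ gives
\[
\limsup_{L,L'\to\infty}|\log c_L(\gamma)-\log c_{L'}(\gamma)|\le2C\sqrt\kappa
\]
for every small $\kappa$. So the limit \eqref{const} exists in $(0,\infty)$. Letting $L\to\infty$ and then $\kappa\to0$ in \eqref{last} completes the proof. \qed

\end{document}
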